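\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Hyp}[Theo]{Assumption}
\newtheorem{Prob}[Theo]{Problem}
\newtheorem{Def}[Theo]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\Mbar}{\bar M}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
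\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Iw}{\mathrm{Iw}}
\title{The inverse problem for $p$-adic $L$-functions and Shafarevich--Tate groups of congruent modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We fix a modular Galois representation modulo $p\geq7$ satisfying mild hypotheses, and we consider the newforms of weight two and trivial character which lift it. We show that, up to scalars, their cyclotomic $p$-adic $L$-functions approximate every analytic function over $\Q_p(\mu_{p^\infty})$, and every continuous function from $\Z_p$ to $\Q_p$, which satisfies the functional equation. When the residual Selmer group is trivial, their Iwasawa polynomials approximate every symmetric distinguished polynomial over $\Z_p[\mu_{p^\infty}]$. We also realize every finite abelian $p$-group of the form $B\oplus B$ as the $\mathfrak p$-part of the Shafarevich--Tate group of one of these forms. The proofs use the monodromy at auxiliary Steinberg primes as a system of coordinates for the determinant of the Selmer complex.
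\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation}
\paragraph{Congruences and Iwasawa invariants}
Let $p$ be an odd prime and fix an embedding $\bar\Q\hookrightarrow\bar\Q_p$. Let $\Gamma\simeq1+p\Z_p$ be the Galois group of the cyclotomic $\Z_p$-extension $\Q_\infty/\Q$. Write $\gamma_a$ for the image in $\Gamma$ of $a\in\Z_p^\times$, and put
\[
\gamma=\gamma_{1+p},\qquad T=\gamma^{1/2}-\gamma^{-1/2}.
\]
Then $\Z_p[[\Gamma]]=\Z_p[[T]]$ and inversion on $\Gamma$ sends $T$ to $-T$.

Let $g$ be a $p$-ordinary newform of weight $2$, trivial character and level $N_g$ prime to $p$. Its $p$-adic $L$-function $\Lcal_g$ is a measure on $\Gamma$ interpolating the twisted central values of $L(g,s)$. The power series $L_g=\gamma_{N_g}^{1/2}\Lcal_g$ satisfies
\begin{equation}\label{EqFE}
L_g(-T)=\pm L_g(T),
\end{equation}
where the sign is the root number of $g$ \cite[I.17]{MTT}. Its value at the character $\langle\cdot\rangle^{s-1}$ is $L_p^*(g,s)=\langle N_g\rangle^{(s-1)/2}L_p(g,s)$.

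The reduction of $L_g$ modulo the maximal ideal is rigid. By the work of Greenberg--Vatsal \cite{GV} and Emerton--Pollack--Weston \cite{EPW}, it is determined up to explicit Euler factors by the residual Galois representation of $g$, when the latter is irreducible. This gives a formula for the $\lambda$-invariant in a congruence class, which Ray \cite{Ray} has used to construct forms with prescribed $\lambda$. These results count the zeros of $L_g$, but they do not locate them.

\paragraph{The inverse problem}
Since there are only countably many newforms, the question of which power series occur has to be asked up to approximation.
\begin{Prob}\label{Problem}
Let $g$ range over the newforms with a given residual representation. Which functions are limits of multiples of the $L_g$? Which polynomials are limits of their Weierstrass polynomials? Which groups occur as their Shafarevich--Tate groups?
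\end{Prob}
The complex counterpart of the first question is the subject of the theorems of Voronin \cite{Voronin} and Bagchi \cite{Bagchi} and, for forms of weight $2$ and growing level, of Kowalski \cite{Kowalski}. The $p$-adic random matrix models of \cite{EJV,KSV} suggest that the zeros of $p$-adic $L$-functions obey no law other than their symmetries. As for the third question, Flynn and Shnidman \cite{FS} have shown that the $p$-torsion of the Shafarevich--Tate group is unbounded among geometrically simple abelian varieties over $\Q$. For newforms in a congruence class, we know of no earlier result which prescribes the zeros of $L_g$, its values, or the structure of the Shafarevich--Tate group.

\subsection{Main results}
Let $p\geq7$ and let $\rhobar:G_\Q\to\GL_2(\Fp)$ be a continuous representation. Denote by $\Mbar$ its underlying space, by $N$ its Artin conductor outside $p$, and by $\omega$ the cyclotomic character modulo $p$. The following assumption is in force throughout.
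\begin{Hyp}\label{Hyp}\leavevmode
\begin{enumerate}
\item The representation $\rhobar$ is surjective and $\det\rhobar=\omega$.
\item The $G_{\Q_p}$-module $\Mbar$ has an unramified quotient $\Mbar^-$ of dimension one, whose character $\bar\alpha$ satisfies $\bar\alpha^2\neq1$.
\item For all $\ell\mid N$, the group $H^0(\Q_\ell,\Mbar)$ vanishes.
\item Some prime divides $N$ exactly once.
\end{enumerate}
\end{Hyp}
Such representations exist for every $p\geq7$ (lemma \ref{LemExist}). Let $\Fcal$ be the set of $p$-ordinary newforms of weight $2$, trivial character and level prime to $p$ whose residual representation is $\rhobar$. Let $\Fcal_m$ be the subset of forms whose Fourier coefficients are sent into $\Z_p[\mu_{p^m}]$ by our embedding, and let $\Fcal_\infty$ be the union of the $\Fcal_m$.

\begin{Theo}\label{TheoDisc}
Let $F$ be an analytic function on the disc $|T|<1$, with coefficients in the completion of $\Q_p(\mu_{p^\infty})$, such that $F(-T)=\pm F(T)$. For all $r<1$ and $\varepsilon>0$, there are infinitely many $g\in\Fcal_\infty$ such that
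\[
\sup_{|T|\leq r}|c_gL_g(T)-F(T)|<\varepsilon
\]
for some $c_g\in\Q_p(\mu_{p^\infty})^\times$.
\end{Theo}
By \eqref{EqFE}, no other function is such a limit. In the variable $s$, forms with coefficients in $\Z_p$ suffice, and the limit need not be analytic.

\begin{Theo}\label{TheoCont}
Let $F:\Z_p\to\Q_p$ be continuous and satisfy $F(2-s)=\pm F(s)$ for a fixed sign. For all $\varepsilon>0$, there are infinitely many $g\in\Fcal_0$, of level $N$ times a square-free integer prime to $N$, such that
\[
\sup_{s\in\Z_p}|c_gL_p^*(g,s)-F(s)|<\varepsilon
\]
for some $c_g\in\Q_p^\times$.
\end{Theo}

Let $\Sel(\rhobar)$ be the group of classes in $H^1(\Q,\Mbar)$ which are unramified outside $Np$ and map to zero in $H^1(\Q_p,\Mbar^-)$. When it vanishes, all the zeros can be controlled at once.

\begin{Theo}\label{TheoPoly}
Assume that $\Sel(\rhobar)=0$. Let $P\in\Z_p[\mu_{p^\infty}][T]$ be a distinguished polynomial of degree $d\geq1$ with $P(-T)=(-1)^dP(T)$. For all $n$, there are infinitely many $g\in\Fcal_\infty$ such that $L_g$ is a unit times a distinguished polynomial $P_g$ of degree $d$ with $P_g\equiv P\bmod p^n$.
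\end{Theo}
The polynomial $P_g$ is also the characteristic polynomial of the dual Selmer group of $g$ over $\Q_\infty$. The theorem applies for instance to the $p$-torsion of $X_0(11)$, for all $p\geq7$ different from $11$ with $a_p\not\equiv0,\pm1\bmod p$. The next two statements again hold for any $\rhobar$ satisfying assumption \ref{Hyp}.

\begin{Cor}\label{CorField}
Every finite extension of $\Q_p$ is generated by a zero of $L_g$ for some $g\in\Fcal_0$.
\end{Cor}

Let $A_g/\Q$ be an abelian variety attached to $g$, chosen in its isogeny class so that the ring of integers of the Hecke field acts on it. Let $\mathfrak p$ be the prime of this ring given by our embedding.

\begin{Theo}\label{TheoSha}
For every finite abelian $p$-group $B$, there are infinitely many $g\in\Fcal_0$ such that $A_g(\Q)$ is finite and $\Sha(A_g/\Q)[\mathfrak p^\infty]\simeq B\oplus B$.
\end{Theo}

\subsection{Outline of the proofs}
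\paragraph{Monodromy as a system of coordinates}
We raise the level at a set $Q$ of primes which are admissible in the sense of Bertolini and Darmon \cite{BD}. At $q\in Q$, the Galois representation of $g$ has a monodromy parameter $t_q$, the analogue of the valuation of a Tate period. The Selmer complex of $g$ over the Iwasawa algebra is given by a square matrix, as in \cite{MR,Nek}. If $Q$ is large enough, its residual $H^2$ is a sum of local groups, so the linear part of the matrix can be computed locally. The essential block of this linear part is
\[
T-\diag(t_q)\,\mathsf L,
\]
where $\mathsf L$ is an alternating matrix over $\Fp$ which we can choose freely by Chebotarev's theorem. For a suitable choice, and after rescaling $T$ and the $t_q$ by a uniformizer, the map sending $(t_q)$ to the determinant is a submersion onto the monic polynomials of the correct parity. The way Selmer groups change at admissible primes is familiar from \cite{BD,Howard,Zhang}, and the local computation is a tame relative of the one in \cite{GS}.

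\paragraph{Moving the monodromy}
At a fixed level there are only finitely many forms, so the $t_q$ cannot vary. We move them one digit at a time by adding further Steinberg primes. Their sign is chosen so that the Selmer complex does not see them. This step uses the lifting method of Ramakrishna \cite{Ram,Taylor} and the argument with pairs of primes of Khare, Larsen and Ramakrishna \cite{KLR}. Lifts with prescribed local behavior are also constructed in \cite{CP,FKP}. We need more control over the added primes than we can quote from these works, so we give a complete proof.

The main conjecture of Kato and Skinner--Urban identifies the determinant with $L_g$ up to a unit of the Iwasawa algebra. The congruences of \cite{Vatsal,EPW} show that this unit moves too slowly to disturb the approximation.

\paragraph{Discussion of the hypotheses}
Conditions 1 and 2 of assumption \ref{Hyp} are used in the lifting argument. Conditions 2 and 3 remove local terms from the Selmer complex, and condition 4 comes from \cite{SU}. The scalars $c_g$ cannot be omitted, because $L_g$ is integral with constrained reduction. The restriction to $\Q_p(\mu_{p^\infty})$ comes from the method. We do not control the Hecke fields, nor their primes other than $\mathfrak p$. In particular, we prove nothing about the analogous problem for elliptic curves over $\Q$.

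\section{Notations}
\paragraph{General notations}
Frobenius elements are arithmetic and $\chi$ is the $p$-adic cyclotomic character. We fix $b\in\Fp^\times$ different from $\pm1$ and write $[b]$ for its Teichm\"uller lift. We put $s_0=\dim\Sel(\rhobar)$. The space of matrices of trace zero over $\Fp$, with the adjoint action of $\rhobar$, is denoted by $\g$, and its standard basis by $\mathsf h,\mathsf e,\mathsf f$. The trace form identifies $\g(1)$ with the Cartier dual of $\g$. We fix an isomorphism $\bigwedge^2\Mbar\simeq\mu_p$, which identifies $\Mbar$ with its own Cartier dual.

We fix an integer $m\geq0$ and put $\Ocal=\Z_p[\mu_{p^m}]$. Let $\varpi$ be a uniformizer of $\Ocal$, with $\varpi=p$ if $m=0$. Let $\m$ be the maximal ideal of $\Lambda=\Ocal[[T]]$, and let $\Ocal\langle X\rangle$ be the $\varpi$-adic completion of $\Ocal[X]$.

\subsection{$p$-adic $L$-functions}
For $g\in\Fcal_m$, let $\rho_g$ be its Galois representation, of determinant $\chi$, on a free $\Ocal$-module $M_g$. Let $M_g^-$ be the unramified quotient of rank one at $p$, and put $W_g=M_g\otimes\Q_p/\Z_p$. Let $\Sel(\Q_\infty,W_g)$ be the group of classes in $H^1(\Q_\infty,W_g)$ which are locally trivial away from $p$ and vanish at $p$ in the cohomology of $M_g^-\otimes\Q_p/\Z_p$. As $\bar\alpha\neq1$, this is Greenberg's Selmer group.

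We normalize $\Lcal_g\in\Lambda$ by a canonical period, so that it is well defined up to $\Ocal^\times$. Let $P_v(g,Y)$ be the Euler polynomial of $g$ at $v$. We use two known results.

\begin{Theo}[\cite{Kato,SU}; see {\cite[Theorem A]{Skinner}}]\label{TheoIMC}
For $g\in\Fcal_m$, assume that $\rhobar$ is ramified at a prime dividing $N_g$ exactly once. Then the dual of $\Sel(\Q_\infty,W_g)$ is a torsion $\Lambda$-module, and $\Lcal_g$ generates its characteristic ideal.
\end{Theo}

\begin{Theo}[\cite{Vatsal}, {\cite[Section 3]{EPW}}]\label{TheoCong}
Let $g,g'\in\Fcal_m$ satisfy $\rho_g\equiv\rho_{g'}\bmod\varpi^n$, and let $\Sigma$ be the set of primes dividing $N_gN_{g'}$. There is $c\in\Ocal^\times$ such that
\[
\Lcal_{g'}\prod_{v\in\Sigma}P_v(g',v^{-1}\gamma_v^{-1})\equiv c\,\Lcal_g\prod_{v\in\Sigma}P_v(g,v^{-1}\gamma_v^{-1})\bmod\varpi^n .
\]
\end{Theo}
Indeed, by \cite[Theorem 3.6.2]{EPW}, the two imprimitive $L$-functions are, up to $\Ocal^\times$, specializations of one measure with values in the Hecke algebra $\mathbb T_\Sigma(\rhobar)$. The two specialization maps agree modulo $\varpi^n$.

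\subsection{Admissible primes}\label{SubAdm}
A prime $v\nmid Np$ is \emph{admissible} if $v\equiv b\bmod p$ and $\rhobar$ sends Frobenius at $v$ to a conjugate of $\epsilon\diag(b,1)$ with $\epsilon=\pm1$. We call it \emph{positive} or \emph{negative} according to $\epsilon$. We always choose a decomposition group at $v$, and a Frobenius element $\sigma_v$ in it, such that $\rhobar(\sigma_v)=\epsilon\diag(b,1)$.

For an unramified character $\xi$ with values in $\Fp^\times$, the group $H^1(\Q_v,\xi)$ vanishes unless $\xi$ is $1$ or $\omega$. The group $H^1(\Q_v,\Fp)$ is spanned by the unramified homomorphism $\nu$ with $\nu(\sigma_v)=1$. The group $H^1(\Q_v,\mu_p)$ is spanned by the Kummer class $(v)$, which is ramified. In particular, $\Mbar$ has no local cohomology at a negative prime.

Let $U$ be $\g$ or $\g(1)$, or let $U=\Mbar$ if $v$ is positive. In the standard basis of $U$, exactly one vector is fixed by $\sigma_v$: it is $\mathsf h$, $\mathsf f$ and the second basis vector respectively. For $x\in H^1(\Q_v,U)$, let $\varphi_v(x)$ be the coordinate of $x(\sigma_v)$ on this vector. The space $H^1(\Q_v,U)$ has dimension two, and the local Tate pairing has the form
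\begin{equation}\label{EqPairing}
\langle x,y\rangle_v=\varphi_v(x)r_v(y)+r_v(x)\varphi_v(y),
\end{equation}
where each $r_v$ is a linear form whose kernel is the unramified line. For $U=\Mbar$, the determinant pairing identifies the first coordinate line with $\mu_p$. We normalize signs so that $x=r_v(x)(v)+\varphi_v(x)\nu$ in the resulting decomposition $\Mbar=\mu_p\oplus\Fp$.

\subsection{Deformations}
If $m\geq1$, we fix a prime $\ell_m\nmid N$, congruent to $1$ modulo $p^m$, at which Frobenius has eigenvalues $b,b^{-1}$ on $\Mbar$. We also fix a character $\psi$ of order $p^m$ of the inertia group at $\ell_m$. Note that $\Mbar$ has no local cohomology at $\ell_m$. If $m=0$, we put $\ell_m=1$ and ignore all conditions at $\ell_m$.

For a finite set $S$ of admissible primes, let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $Np\ell_m\infty$.

\begin{Def}
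A lift of $\rhobar$ to a complete local $\Ocal$-algebra is \emph{of type $S$} if it factors through $G_S$, has determinant $\chi$, and satisfies the following local conditions.
\begin{enumerate}
\item At $p$, it has an unramified quotient of rank one lifting $\Mbar^-$.
\item At $\ell\mid N$, it is minimally ramified in the sense of \cite[Section 2.4.4]{CHT}.
\item At $\ell_m$, it is $\xi\oplus\chi\xi^{-1}$, where $\xi$ restricts to $\psi$ on inertia and lifts the unramified character sending Frobenius to $b$.
\item At $v\in S$, it is an extension of $\eta$ by $\eta\chi$, where $\eta$ is the unramified character sending $\sigma_v$ to the sign of $v$.
\end{enumerate}
\end{Def}

These local conditions are formally smooth over $\Ocal$. Their tangent spaces $\Ncal_v\subset H^1(\Q_v,\g)$ have dimension $\dim H^0(\Q_v,\g)$ for $v\neq p$, and one more for $v=p$; see \cite{Ram,Taylor,CHT}. At $\ell_m$, the tangent space is the unramified line. At $v\in S$, it is the line $\ker\varphi_v$, which is the cohomology of $\Fp\mathsf e\simeq\mu_p$.

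Let $\Sel_S(\g)$ be the Selmer group defined by the $\Ncal_v$, and let $\Sel_S(\g(1))$ be the dual Selmer group. They have the same dimension by the Greenberg--Wiles formula. We say that $S$ is \emph{rigid} if they vanish. In that case, obstruction theory \cite[Section 1]{Taylor} shows that for each $n$ there is exactly one lift of type $S$ to $\Ocal/\varpi^n$, up to conjugation. These lifts define a lift $\rho_S$ to $\Ocal$.

\begin{Lem}\label{LemModular}
If $S$ is rigid, then $\rho_S$ is attached to a newform $g_S\in\Fcal_m$ of level $N\ell_m^2\prod_{v\in S}v$.
\end{Lem}
\begin{proof}
The representation $\rhobar$ is modular by \cite{KW}. Since $\bar\alpha^2\neq1$, the ordinary representation $\rho_S|_{G_{\Q_p}}$ is crystalline. Hence $\rho_S$ comes from a form in $\Fcal_m$ by \cite{Wiles,TW,Diamond}. If $\rho_S$ were unramified at $v\in S$, the eigenvalues of Frobenius would be $\pm v$ and $\pm1$, contrary to the Weil bound. The formula for the level follows.
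\end{proof}

\begin{Lem}\label{LemExist}
For every $p\geq7$, there is an elliptic curve $E/\Q$ such that $E[p]$ satisfies assumption \ref{Hyp}.
\end{Lem}
\begin{proof}
By the Chinese remainder theorem, we may choose $E$ with good reduction and $a_p=2$ at $p$, with reduction of type $I_1$ at $2$, and with a Frobenius polynomial which is irreducible modulo $p$. The image of $G_\Q$ is then irreducible and contains a transvection, so it is $\GL_2(\Fp)$. Thus conditions 1, 2 and 4 hold, as does condition 3 at $\ell=2$.

At an odd bad prime, at most two of the four local characters of order dividing $2$ occur in $E[p]$. Twist $E$ by a quadratic character which is locally trivial at $2$ and $p$ and whose component at each odd bad prime does not occur. This ensures condition 3 at these primes. At any new bad prime, inertia acts through $-1$.
\end{proof}

\section{Lifts with prescribed monodromy}
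\subsection{Independence of cohomology classes}
Let $\rho$ be either $\rhobar$ or a lift of some type to $\Ocal$. Let $K_\rho$ be the compositum of $\Q(\mu_{p^\infty})$ and the field cut out by $\rho$. As $\GL_2(\Fp)$ has no quotient of order $p$, we have $\Gal(K_{\rhobar}/\Q)=\GL_2(\Fp)\times\Gamma$.

\begin{Lem}\label{LemIndep}
If $\rho$ is a lift to $\Ocal$, its image consists of all elements of $\GL_2(\Ocal)$ with determinant in $\Z_p^\times$.

In both cases, let $H_0$, $H_1$, $H_2$ be finite subgroups of $H^1(\Q,\Mbar)$, $H^1(\Q,\g)$, $H^1(\Q,\g(1))$ respectively, and assume that the classes in $H_1$ are unramified at $\ell_m$. Then the evaluation map
\[
G_{K_\rho}\longrightarrow\Hom(H_0,\Mbar)\times\Hom(H_1,\g)\times\Hom(H_2,\g(1))
\]
is surjective.
\end{Lem}
\begin{proof}
Let $J$ be the kernel of $\SL_2(\Ocal)\to\SL_2(\Fp)$. Since $[\g,\g]=\g$, reduction modulo $\varpi^2$ identifies the abelianization of $J$ with $\g$. Denote the quotient map by $\pi:J\to\g$.

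Suppose that $\rho$ is a lift. If $m=0$, its image contains $\SL_2(\Z_p)$ by \cite[IV.3.4, Lemma 3]{Serre}. If $m\geq1$, inertia at $\ell_m$ provides an element of $J$ with eigenvalues $\zeta^{\pm1}$, where $\zeta-1$ is a uniformizer. This element is not killed by $\pi$. As $\g$ is irreducible, the intersection of $J$ with the image maps onto $\g$, and so equals $J$. The first assertion follows from the description of $\Gal(K_{\rhobar}/\Q)$.

The modules $\Mbar$, $\g$ and $\g(1)$ are absolutely irreducible and pairwise non-isomorphic. It is therefore enough to show that no non-zero class of $H_i$ is inflated from $\Gal(K_\rho/\Q)$. This group has a central element acting by $b$ on $\Mbar$ and by $b^2$ on $\g(1)$, which settles the cases $i=0,2$.

For $i=1$, recall that $H^1(\GL_2(\Fp),\g)=0$ when $p\geq7$ \cite[Lemma 2.48]{DDT}. A non-zero inflated class thus restricts to a non-zero equivariant homomorphism on the kernel of $\Gal(K_\rho/\Q)\to\GL_2(\Fp)$. For $\rho=\rhobar$ this kernel is central, so there is no such homomorphism. For a lift, the kernel is the product of $J$ and a central subgroup, so the homomorphism is a non-zero multiple of $\pi$. If $m\geq1$, the class is then ramified at $\ell_m$. If $m=0$, it splits $\SL_2(\Z/p^2)\to\SL_2(\Fp)$, contrary to the lemma of Serre just quoted.
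\end{proof}

If $\tau\in G_{K_\rho}$, a cocycle $x$ satisfies $x(\tau\sigma)=x(\tau)+x(\sigma)$. By lemma \ref{LemIndep} and Chebotarev's theorem, when choosing an admissible prime $v$ we may therefore prescribe independently the image of $\sigma_v$ in a finite quotient of $\Gal(K_\rho/\Q)$ and the linear forms $\varphi_v$ on the $H_i$.

\begin{Lem}\label{LemRigid}
Every finite set $S$ of admissible primes becomes rigid after adding finitely many negative primes. Given $n$ and a lift $\rho$ of some type to $\Ocal$, the added primes can be chosen so that $\rho(\sigma_v)\equiv-\diag([b],1)\bmod\varpi^n$.
\end{Lem}
\begin{proof}
If $S$ is not rigid, take non-zero classes $x\in\Sel_S(\g)$ and $y\in\Sel_S(\g(1))$. Choose a negative prime $v\notin S$ as in the statement, with $\varphi_v(x)\neq0$ and $\varphi_v(y)\neq0$. By global reciprocity against $y$, every class in $\Sel_{S\cup\{v\}}(\g)$ is unramified at $v$. So this group is the kernel of $\varphi_v$ on $\Sel_S(\g)$, and its dimension has dropped.
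\end{proof}

\subsection{Changing one digit}
\begin{Prop}\label{PropDigit}
Let $S$ be rigid and let $Q$ be its set of positive primes. Let $n,e\geq1$ and $z\in\bigoplus_{q\in Q}\Ncal_q$. There is a set $V$ of at most two negative primes outside $S$ with the following properties.
\begin{enumerate}
\item The set $S'=S\cup V$ is rigid, and $\gamma_v\in\Gamma^{p^e}$ for all $v\in V$.
\item After conjugation, $\rho_{S'}\equiv(1+\varpi^nh)\rho_S\bmod\varpi^{n+1}$, where $h$ is a cocycle with values in $\g$ whose class at each $q\in Q$ is $z_q$.
\item We have $\rho_S(\sigma_v)\equiv-\diag(v,1)\bmod\varpi^n$ for all $v\in V$.
\end{enumerate}
\end{Prop}
\begin{proof}
If $z=0$, take $V$ empty. Assume $z\neq0$ and put $\rho=\rho_S$.

\emph{Step 1: a Chebotarev set.}
Let $H\subset H^1(G_S,\g(1))$ be the dual Selmer group with no condition at $Q$. As $S$ is rigid, Poitou--Tate duality shows that the local pairings put $H$ in perfect duality with $\bigoplus_{q\in Q}\Ncal_q$. Put $\theta=1+\varpi^n$. By lemma \ref{LemIndep}, there is $\sigma\in G_\Q$ such that
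\[
\rho(\sigma)=-\diag([b]\theta,\theta^{-1})
\]
and such that the $\mathsf f$-coordinate of $y(\sigma)$ is $-\sum_q\langle z_q,y\rangle_q$ for all $y\in H$.

Let $K/\Q$ be the finite Galois extension cut out by $\rho\bmod\varpi^{n+1}$, by $\mu_{p^{e+1}}$ and by $H$. Let $\Ccal$ be the set of primes $v\nmid Np\ell_m$ outside $S$ which have a Frobenius element $\sigma_v$ equal to $\sigma$ on $K$. They are negative admissible primes and satisfy property 3. Since $\chi(\sigma)=[b]$, they also satisfy $\gamma_v\in\Gamma^{p^e}$.

Two choices of $\sigma_v$ are conjugate, up to inertia, by an element with diagonal image under $\rhobar$. Such a change leaves $\varphi_v$ unchanged on $H^1(\Q,\g)$ and multiplies it by a scalar on $H^1(\Q,\g(1))$. This scalar is $1$, because the restriction of $\varphi_v$ to $H$ is a prescribed non-zero form. So the forms $\varphi_v$ and $r_v$ depend only on $v\in\Ccal$.

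\emph{Step 2: the classes attached to a prime.}
Let $v\in\Ccal$. By rigidity and Poitou--Tate duality, there is a unique class $h_v\in H^1(G_{S\cup\{v\}},\g)$ which satisfies the local conditions of type $S$ away from $v$ and has $r_v(h_v)=1$. In the same way, there is a unique $y_v\in H^1(G_{S\cup\{v\}},\g(1))$ which satisfies the dual conditions away from $v$ and has $r_v(y_v)=1$.

For $y\in H$, reciprocity and \eqref{EqPairing} give
\[
\sum_{q\in Q}\langle h_v,y\rangle_q=-\varphi_v(y)=\sum_{q\in Q}\langle z_q,y\rangle_q .
\]
Hence $h_v$ restricts to $z$ at $Q$. For distinct $v,w\in\Ccal$, reciprocity applied to $h_w$ and $y_v$ gives
\begin{equation}\label{EqRecip}
\varphi_v(h_w)=-\varphi_w(y_v).
\end{equation}

\emph{Step 3: the choice of $V$.}
Choose $\kappa\in\Fp$ such that the set $\Ccal_\kappa$ of $v\in\Ccal$ with $\varphi_v(h_v)=\kappa$ has upper density at least $1/p$ in $\Ccal$. If $\kappa=-1$, take $V=\{v\}$ with $v\in\Ccal_\kappa$, and put $h=h_v$.

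Otherwise put $\lambda=-2-\kappa$ and take distinct primes $v_1,\dots,v_t\in\Ccal_\kappa$. A non-trivial combination of the $h_{v_i}$, or of the $y_{v_i}$, is ramified at some $v_i$, so it is non-zero on $G_K$. These classes therefore define a surjection $G_K\to(\g\times\g(1))^t$. By Chebotarev's theorem and \eqref{EqRecip}, the vector
\[
\bigl(\varphi_w(h_{v_i}),\varphi_{v_i}(h_w)\bigr)_{1\leq i\leq t}
\]
is equidistributed in $\Fp^{2t}$ as $w$ ranges over $\Ccal$. The set of $w$ for which none of these $t$ pairs equals $(\lambda,\lambda)$ has density $(1-p^{-2})^t$ in $\Ccal$, which is less than $1/p$ for large $t$. So there are $v,w\in\Ccal_\kappa$ with $\varphi_w(h_v)=\varphi_v(h_w)=\lambda$. Take $V=\{v,w\}$ and put $h=(h_v+h_w)/2$.

In both cases, $h$ restricts to $z$ at $Q$ and $\varphi_v(h)=-1$ for all $v\in V$. Moreover the matrix $(\varphi_v(h_w))_{v,w\in V}$ is invertible: its determinant is $-1$ in the first case and $\kappa^2-\lambda^2=-4(1+\kappa)$ in the second.

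\emph{Step 4: conclusion.}
A class in $\Sel_{S'}(\g)$ is a combination of the $h_w$, $w\in V$, which is killed by every $\varphi_v$ with $v\in V$. So it vanishes, and $S'$ is rigid. For $v\in V$, we have
\[
\rho(\sigma_v)\equiv(1+\varpi^n\mathsf h)\cdot\bigl(-\diag(v,1)\bigr)\bmod\varpi^{n+1}.
\]
Since $\varphi_v(h)=-1$, the restriction of $(1+\varpi^nh)\rho\bmod\varpi^{n+1}$ to $G_{\Q_v}$ differs from $\eta\chi\oplus\eta$ by a class in $\ker\varphi_v=\Ncal_v$. At the other places, $h$ satisfies the local conditions. Hence this lift is of type $S'$, and by uniqueness it is the reduction of $\rho_{S'}$.
\end{proof}

\begin{Cor}\label{CorCong}
In proposition \ref{PropDigit}, put $g=g_S$ and $g'=g_{S'}$. There are $c\in\Ocal^\times$ and $E\in1+(\gamma^{p^e}-1)\Lambda$ such that $L_{g'}\equiv cEL_g\bmod\varpi^n$.
\end{Cor}
\begin{proof}
At a prime dividing $N_g$, the two Euler polynomials agree: they are $1$ or $1\pm Y$, with a sign determined by $\rhobar$. For $v\in V$, we have $P_v(g',Y)=1+Y$ and $P_v(g,Y)\equiv(1+Y)(1+vY)\bmod\varpi^n$. The common factors in theorem \ref{TheoCong} are non-zero modulo $\varpi$, so they can be cancelled. This gives the result with $E=\prod_{v\in V}(\gamma_v^{1/2}+\gamma_v^{-1/2})/2$.
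\end{proof}

\section{The determinant of the Selmer complex}
\subsection{The Selmer matrix}
In this subsection and the next, $S$ is a rigid set whose set $Q$ of positive primes satisfies
\begin{equation}\label{EqStrict}
\Sel(\rhobar)\longrightarrow\bigoplus_{q\in Q}H^1(\Q_q,\Mbar)\quad\text{is injective.}
\end{equation}
We put $k=|Q|$. Let $A$ be a complete local noetherian ring with residue field $\Fp$. Let $M$ be a representation of $G_S$ over $A$ lifting $\Mbar$, equipped with a $G_{\Q_p}$-quotient $M^-$ which is free of rank one and lifts $\Mbar^-$. Define
\[
C(M)=\operatorname{Cone}\bigl(\mathrm R\Gamma(G_S,M)\to\mathrm R\Gamma(\Q_p,M^-)\bigr)[-1].
\]
This complex is perfect and commutes with change of the ring $A$; see \cite{Nek} or \cite[Proposition 1.6.5]{FK}. It does not change when negative primes are added to $S$, since $\Mbar$ has no local cohomology at such primes.

\begin{Lem}\label{LemResidual}
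The complex $C(\Mbar)$ has cohomology only in degrees $1$ and $2$, of dimension $k$ in each. Its $H^1$ is the group $\Sel^Q(\rhobar)$ obtained from $\Sel(\rhobar)$ by allowing ramification at $Q$. Localization identifies its $H^2$ with $\bigoplus_{q\in Q}H^2(\Q_q,\Mbar)$.
\end{Lem}
\begin{proof}
Let $\Mbar^+$ be the kernel of $\Mbar\to\Mbar^-$. The groups $H^0$ and $H^2$ of $\Q_p$ with values in $\Mbar^\pm$ vanish. The description of $H^1$, and the vanishing outside degrees $1$ and $2$, follow from the long exact sequence of the cone.

The Selmer group dual to $\Sel^Q(\rhobar)$ is the kernel of \eqref{EqStrict}, which is zero. By Poitou--Tate duality, $H^1(G_S,\Mbar)$ then surjects onto $H^1(\Q_p,\Mbar^-)$, and $H^2(G_S,\Mbar)$ is the sum of the local $H^2$. Only the primes of $Q$ contribute to this sum, each by one dimension. Finally, the Euler characteristic of $C(\Mbar)$ is zero because $\rhobar$ is odd.
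\end{proof}

Fix a basis $(x_j)$ of $\Sel^Q(\rhobar)$, and give $H^2(C(\Mbar))$ the basis formed by the classes $\nu\cup(q)$. Define two square matrices over $\Fp$, with rows indexed by $Q$, by
\[
\mathsf R=(r_q(x_j)),\qquad\mathsf A=(\varphi_q(x_j)).
\]
Put $g=g_S$ and let $G_\Q$ act on $\Lambda$ through $G_\Q\to\Gamma\subset\Lambda^\times$. By lemma \ref{LemResidual}, the complex $C(M_g\otimes\Lambda)$ is represented by a map $\Phi:\Lambda^k\to\Lambda^k$ in degrees $1$ and $2$, with entries in $\m$, in bases lifting the chosen ones. We call $\Phi$ a \emph{Selmer matrix} of $g$. It is unique up to multiplication on either side by matrices congruent to $1$ modulo $\m$.

\begin{Prop}\label{PropDet}
We have $L_g=u\det\Phi$ with $u\in\Lambda^\times$.
\end{Prop}
\begin{proof}
Let $Y$ be the cokernel of $H^1_\Iw(G_S,M_g)\to H^1_\Iw(\Q_p,M_g^-)$. The definition of the cone and Poitou--Tate duality give exact sequences
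\begin{gather*}
0\to Y\to\operatorname{coker}\Phi\to H^2_\Iw(G_S,M_g)\to0,\\
0\to Y\to\Sel(\Q_\infty,W_g)^\vee\to H^2_\Iw(G_S,M_g)\to\bigoplus_{v\mid pN_g}H^2_\Iw(\Q_v,M_g).
\end{gather*}
The term at $v$ is dual to the sum of the $H^0(\Q_{\infty,w},W_g)$ for $w\mid v$. It vanishes if $v\notin Q$. If $v\in Q$, then $\rho_g$ is ramified at $v$ by lemma \ref{LemModular}. Its inertia invariants form the line with character $\chi$, which is non-trivial over $\Q_{\infty,w}$ because $b\neq1$. So the term at $v$ is finite.

Thus $\operatorname{coker}\Phi$ and the dual Selmer group have the same characteristic ideal, and we conclude by theorem \ref{TheoIMC}. The convention for the action of $\Gamma$ on duals does not matter, by \eqref{EqFE}.
\end{proof}

\subsection{First-order variation}
For $q\in Q$, the $G_{\Q_q}$-module $M_g$ is an extension of $\Ocal$ by $\Ocal(1)$ lifting $\mu_p\oplus\Fp$. Its class in $H^1(\Q_q,\Ocal(1))=\Ocal\cdot(q)$ is $t_q(q)$ with $t_q\in\varpi\Ocal$. Put
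\[
d_q=t_q/\varpi\bmod\varpi,\qquad\mathsf D=\diag(d_q).
\]
We identify $\Ncal_q=H^1(\Q_q,\mu_p)$ with $\Fp$ by means of $(q)$.

\begin{Prop}\label{PropFirstOrder}\leavevmode
\begin{enumerate}
\item We have $\Phi\equiv T\mathsf R-\varpi\mathsf D\mathsf A\bmod\m^2$.
\item Let $S'$ be given by proposition \ref{PropDigit}. Then $g_{S'}$ has a Selmer matrix $\Phi'$ with
\[
\Phi'\equiv\Phi-\varpi^n\diag(z_q)\mathsf A\bmod\varpi^n\m .
\]
\end{enumerate}
\end{Prop}
\begin{proof}
We start with a local computation. Let $A$ be a local ring of length two, with maximal ideal $(\delta)$, and let $M$ be as above. Then $C(M)$ is represented by $\delta$ times the matrix of the connecting map $\beta:H^1(C(\Mbar))\to H^2(C(\Mbar))$ of the sequence $0\to\Mbar\to M\to\Mbar\to0$. By lemma \ref{LemResidual}, $\beta$ is determined by the local connecting maps at $Q$.

Suppose that $M|_{G_{\Q_q}}$ is the extension of $A$ by $A(1)$ with class $d\delta(q)$, twisted by the unramified character sending $\sigma_q$ to $1+c\delta$. The connecting map of $A(1)\oplus A$ is zero, because $(q)$ and $\nu$ lift. The connecting map of $M$ is therefore the cup product with the class $c\nu\cdot\mathrm{Id}+d(q)\cdot\mathsf e$. This gives
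\begin{equation}\label{EqBock}
\beta(x)_q=\bigl(c\,r_q(x)-d\,\varphi_q(x)\bigr)\,\nu\cup(q).
\end{equation}

An element of $\m/\m^2$ is determined by its images in $\Lambda/(\varpi,T^2)$ and $\Lambda/(\varpi^2,T)$. For the second ring, we have $(c,d)=(0,d_q)$. For the first, we have $(c,d)=(c_q,0)$, where $\gamma_q=\gamma^{c_q}$. Hence
\[
\Phi\equiv T\diag(c_q)\mathsf R-\varpi\mathsf D\mathsf A\bmod\m^2 .
\]
Assertion 1 is this formula under the normalization
\begin{equation}\label{EqGamma}
\gamma_q\equiv\gamma\bmod\Gamma^p\quad\text{for all }q\in Q,
\end{equation}
which we impose whenever it is used.

For assertion 2, let $R$ be the ring of pairs $(a,a')\in\Ocal^2$ with $a\equiv a'\bmod\varpi^n$. The pair $(\rho_S,\rho_{S'})$ is a representation of $G_{S'}$ over $R$. It has a quotient of rank one at $p$, as the two residual characters at $p$ are distinct. Its complex over $R[[T]]$ is represented by a pair $(\Phi,\Phi')$ of Selmer matrices which are congruent modulo $\varpi^n$. Since $\Lambda$ embeds diagonally in $R[[T]]$, we may assume that the first one is the given matrix.

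The formula
\[
(a,a')\longmapsto\bar a+\delta\,\overline{(a'-a)/\varpi^n},\qquad T\longmapsto0
\]
defines a ring homomorphism $R[[T]]\to\Fp[\delta]/(\delta^2)$. It sends the representation to $(1+\delta h)\rhobar$, and the pair of matrices to $\delta$ times the reduction of $(\Phi'-\Phi)/\varpi^n$ modulo $\m$. Now apply \eqref{EqBock} with $(c,d)=(0,z_q)$.
\end{proof}

\subsection{The choice of the positive primes}
\begin{Lem}\label{LemPrimes}
Let $\mathsf L$ be an alternating matrix of size $d$ over $\Fp$. There is a set $Q=Q_0\sqcup Q_1$ of arbitrarily large positive primes, with $|Q_0|=s_0$ and $|Q_1|=d$, satisfying \eqref{EqStrict} and \eqref{EqGamma}, and a basis of $\Sel^Q(\rhobar)$ for which
\[
\mathsf R=\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad\mathsf A=\begin{pmatrix}1&*\\0&\mathsf L\end{pmatrix}.
\]
\end{Lem}
\begin{proof}
All primes are chosen by lemma \ref{LemIndep} for $\rhobar$, subject to \eqref{EqGamma}. We construct $q_1,\dots,q_d$ and classes $x_j\in\Sel^{\{q_j\}}(\rhobar)$ with $r_{q_j}(x_j)=1$. Suppose this has been done for $j<i$. The classes $x_j$ are independent modulo $\Sel(\rhobar)$. So we may choose $q_i$ such that $\varphi_{q_i}$ vanishes on $\Sel(\rhobar)$ and $\varphi_{q_i}(x_j)=\mathsf L_{ij}$ for $j<i$.

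The local conditions defining $\Sel(\rhobar)$ are self-dual, and this group is locally trivial at $q_i$. Poitou--Tate duality therefore provides $x_i$. Reciprocity and \eqref{EqPairing} give $\varphi_{q_i}(x_j)+\varphi_{q_j}(x_i)=0$ for all $i,j$, including $i=j$. Hence $(\varphi_{q_i}(x_j))=\mathsf L$.

Put $Q_1=\{q_1,\dots,q_d\}$. Choose a basis of $\Sel(\rhobar)$, and then choose $Q_0$ so that the $\varphi_q$, $q\in Q_0$, form the dual basis. Then \eqref{EqStrict} holds. By lemma \ref{LemResidual}, this basis followed by $x_1,\dots,x_d$ is a basis of $\Sel^Q(\rhobar)$.
\end{proof}

It remains to find a good matrix $\mathsf L$.

\begin{Lem}\label{LemSubmersion}
Let $\bar G\in\Fp[X]$ be monic of degree $d\geq1$, with $\bar G(-X)=(-1)^d\bar G(X)$ and $\bar G(0)=0$. There are an alternating matrix $\mathsf L$ of size $d$ and a point $(\delta_i)\in\Fp^d$ with the following property. At this point, the polynomial $P=\det(X-\diag(\delta_i)\mathsf L)$ equals $\bar G$, and the derivatives $\partial P/\partial\delta_i$ span the space of polynomials of degree less than $d$ and of parity $(-1)^d$.
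\end{Lem}
\begin{proof}
Suppose first that $d=2r+1$. Let $U=\Fp[t]/(\bar G)$. For $x,y\in U$, let $(x,y)$ be the coefficient of $t^{2r}$ in the remainder of $x(t)y(-t)$ modulo $\bar G$. This form is symmetric and non-degenerate. Multiplication by $t$ is a skew-adjoint operator $\mathsf B$ with characteristic polynomial $\bar G$. The adjugate of $X-\mathsf B$ is multiplication by $(\bar G(X)-\bar G(t))/(X-t)$. It follows that
\[
K(x):=\bigl(\operatorname{adj}(X-\mathsf B)x,x\bigr)
\]
is the remainder of $x(X)x(-X)$ modulo $\bar G$. In particular $K(t^i)=(-1)^iX^{2i}$ for $0\leq i\leq r$.

The vector $t^r$ is not isotropic, and $1,\dots,t^{r-1}$ span a maximal isotropic subspace of its orthogonal complement. Complete them to a hyperbolic basis of this complement by vectors $f_0,\dots,f_{r-1}$. For any non-zero scalars $c_i$, the vectors $t^r$ and $t^i\pm c_if_i$ form an orthogonal basis of $U$. The span of their images under $K$ contains $K(t^r)$ and all the $K(t^i)+c_i^2K(f_i)$.

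The determinant of these $r+1$ polynomials in the basis $1,X^2,\dots,X^{2r}$ is affine in each $c_i^2$ and is non-zero at the origin. So it is non-zero for some choice of $c_i\in\{1,2\}$. We obtain an orthogonal basis $(e_i)$ such that the $K(e_i)$ span the even polynomials of degree at most $2r$.

Put $\delta_i=(e_i,e_i)^{-1}$ and $\mathsf L_{ij}=(e_i,\mathsf Be_j)$. The matrix of $\mathsf B$ is $\diag(\delta_i)\mathsf L$, so $P=\bar G$. The $i$-th principal minor of size $d-1$ of $X-\mathsf B$ is $\delta_iK(e_i)$. Expanding along the $i$-th row gives
\[
\delta_i\,\partial P/\partial\delta_i=\bar G-\delta_iXK(e_i).
\]
These odd polynomials have degree less than $d$, and they span the odd polynomials modulo $\bar G$. This proves the lemma for odd $d$.

If $d$ is even, apply this construction to $\bar G/X$. Border the matrix $\mathsf L$ by $\mathsf L_{id}=-\mathsf L_{di}=(e_i,1)$ and put $\delta_d=0$. Then $P=\bar G$ and $\partial P/\partial\delta_d=K(1)=1$. The other derivatives are $X$ times the previous ones, so they span $X^2,X^4,\dots,X^{d-2}$.
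\end{proof}

\section{Proofs of the main results}
\subsection{Successive approximation}
\begin{Prop}\label{PropMain}
Let $G\in\Ocal[X]$ be monic of degree $d\geq1$, with $G(-X)=(-1)^dG(X)$ and $G(0)\in\varpi\Ocal$. Let $F\in\Ocal[X]$ have the same parity as $G$, and let $n\geq1$. There are infinitely many rigid sets $S$ such that, for some $c\in\Ocal^\times$, the series
\[
\mathcal A(X)=c\,\varpi^{-s_0-d}L_{g_S}(\varpi X)
\]
belongs to $\Ocal\langle X\rangle$ and satisfies
\begin{equation}\label{EqTarget}
\mathcal A\equiv G\bmod\varpi,\qquad\mathcal A\equiv\varpi^{s_0+1}F\bmod(G,\varpi^n).
\end{equation}
\end{Prop}
\begin{proof}
\emph{The first approximation.}
Apply lemma \ref{LemSubmersion} to the reduction $\bar G$ of $G$, and lemma \ref{LemPrimes} to the resulting matrix $\mathsf L$. This gives a set $Q$ of $k=s_0+d$ positive primes. There are infinitely many choices for $Q$, and all later steps only add negative primes. So it is enough to construct one $S$ for each $Q$.

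Enlarge $Q$ to a rigid set by lemma \ref{LemRigid}. Proposition \ref{PropDigit} with exponent $1$ replaces $d_q$ by $d_q+z_q$. We may therefore arrange that $d_q=-1$ for $q\in Q_0$ and $d_{q_i}=\delta_i$ for $q_i\in Q_1$.

Let $S$ be any rigid set with these positive primes and these $d_q$. Let $\Phi$ be a Selmer matrix of $g=g_S$. By proposition \ref{PropFirstOrder}, the matrix $\Phi(\varpi X)/\varpi$ has entries in $\Ocal\langle X\rangle$ and reduces to $X\mathsf R-\mathsf D\mathsf A$. So its determinant $\Delta(X)$ reduces to $\bar G$. In particular, the coefficient of $T^d$ in $\det\Phi$ has valuation $k-d=s_0$, and
\begin{equation}\label{EqMu}
\varpi^{s_0+1}\nmid\det\Phi .
\end{equation}

By proposition \ref{PropDet}, we can rescale $L_g$ by an element of $\Ocal^\times$ so that $L_g=u\det\Phi$ with $u(0)=1$. Then
\[
\mathcal A(X)=\varpi^{-k}L_g(\varpi X)=u(\varpi X)\Delta(X)\equiv\bar G\bmod\varpi .
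\]
This is \eqref{EqTarget} for $n=1$. It also shows that the sign in \eqref{EqFE} is $(-1)^d$.

\emph{The induction step.}
Let $n\geq2$ and assume \eqref{EqTarget} for $n-1$. In the free $\Ocal$-module $\Ocal\langle X\rangle/(G)$, write
\[
\mathcal A-\varpi^{s_0+1}F=\varpi^{n-1}\mathcal E .
\]
The functional equation shows that $\mathcal E$ has parity $(-1)^d$. By lemma \ref{LemSubmersion}, we can choose $z$, supported on $Q_1$, such that
\[
\sum_iz_{q_i}\,\partial P/\partial\delta_i\equiv-\mathcal E\bmod(G,\varpi).
\]
Choose $e$ so large that $\gamma^{p^e}-1$, evaluated at $T=\varpi X$, lies in $\varpi^n\Ocal\langle X\rangle$. Apply proposition \ref{PropDigit} to $n$, $e$ and $z$, and let $g'=g_{S'}$. As $n\geq2$, the $d_q$ do not change. Let $\Phi'$ be given by proposition \ref{PropFirstOrder}, and define $\Delta'$, $u'$ and $\mathcal A'$ as above. We have
\[
\Phi'(\varpi X)/\varpi\equiv\Phi(\varpi X)/\varpi-\varpi^{n-1}\diag(z_q)\mathsf A\bmod\varpi^n .
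\]
Since $2(n-1)\geq n$, taking determinants gives
\begin{equation}\label{EqDelta}
\Delta'\equiv\Delta-\varpi^{n-1}\mathcal E\bmod(G,\varpi^n).
\end{equation}

We now compare the units. We have $\det\Phi'\equiv\det\Phi\bmod\varpi^n$, so corollary \ref{CorCong} gives
\[
(u'-cEu)\det\Phi\equiv0\bmod\varpi^n
\]
for some $c\in\Ocal^\times$. If $n>s_0$, then \eqref{EqMu} implies that $u'\equiv cEu\bmod\varpi^{n-s_0}$. Evaluating at $T=0$ gives $c\equiv1\bmod\varpi^{n-s_0}$. By the choice of $e$, and because $u(0)=u'(0)=1$, we obtain for every $n$
\[
(u'/u)(\varpi X)\equiv1\bmod\varpi^{\max(1,\,n-s_0)}.
\]
On the other hand, $\mathcal A$ is divisible by $\varpi^{\min(n-1,\,s_0+1)}$ modulo $G$. The sum of these two exponents is at least $n$. Together with \eqref{EqDelta}, this yields
\begin{align*}
\mathcal A'&=(u'/u)(\varpi X)\,\mathcal A+u'(\varpi X)(\Delta'-\Delta)\\
&\equiv\mathcal A-\varpi^{n-1}\mathcal E\equiv\varpi^{s_0+1}F\bmod(G,\varpi^n).\qedhere
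\end{align*}
\end{proof}

In what follows, it is essential that the exponent $s_0+1$ in \eqref{EqTarget} does not depend on $G$.

\subsection{Proof of theorems \ref{TheoDisc} and \ref{TheoCont}}
\begin{proof}[Proof of theorem \ref{TheoDisc}]
After approximating $F$ on $|T|\leq r$ and rescaling, we may assume that it is a polynomial with coefficients in $\Z_p[\mu_{p^m}]$. We enlarge $m$ so that $|\varpi|>r$. Apply proposition \ref{PropMain} to $F(\varpi X)$ and $G=X^d$, where $(-1)^d$ is the parity of $F$. For $|T|\leq r$, we get
\[
\bigl|\varpi^{-s_0-1}\mathcal A(T/\varpi)-F(T)\bigr|\leq|\varpi|^{-s_0-1}\max\bigl((r/|\varpi|)^d,|\varpi|^n\bigr).
\]
The right-hand side is less than $\varepsilon$ when $d$ and $n$ are large, and $\mathcal A(T/\varpi)$ is a scalar multiple of $L_{g_S}(T)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{TheoCont}]
Take $m=0$. The character $\langle\cdot\rangle^{s-1}$ corresponds to $T=pX(s)$, where
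\[
X(s)=\bigl((1+p)^{(s-1)/2}-(1+p)^{(1-s)/2}\bigr)/p .
\]
The map $s\mapsto X(s)$ is a homeomorphism of $\Z_p$, and $X(2-s)=-X(s)$. By Mahler's theorem, and after symmetrizing and rescaling, we may assume that $F$ is an even or odd polynomial in $X(s)$ with coefficients in $\Z_p$.

Apply proposition \ref{PropMain} with $G=(X^p-X)^n$, where $(-1)^n$ is the parity of this polynomial. Since $|G|\leq p^{-n}$ on $\Z_p$, we obtain
\[
\bigl|p^{-s_0-1}\mathcal A(X(s))-F(s)\bigr|\leq p^{s_0+1-n}
\]
for all $s\in\Z_p$. The assertion about the level is lemma \ref{LemModular}.
\end{proof}

\subsection{Proof of theorem \ref{TheoPoly} and corollary \ref{CorField}}
We apply proposition \ref{PropMain} with $F=0$. As $\mathcal A\equiv G\bmod\varpi$, Weierstrass preparation in $\Ocal\langle X\rangle$ writes $\mathcal A$ as a unit times a monic polynomial $G'$ of degree $d$. By \eqref{EqTarget}, $G$ divides $G'$ modulo $\varpi^n$. Hence
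\begin{equation}\label{EqWeier}
G'\equiv G\bmod\varpi^n .
\end{equation}

\begin{proof}[Proof of theorem \ref{TheoPoly}]
For large $m$, the polynomial $G=\varpi^{-d}P(\varpi X)$ lies in $\Ocal[X]$ and reduces to $X^d$. Since $s_0=0$, the first congruence in \eqref{EqTarget} shows that the first unit coefficient of $L_g$ is that of $T^d$. So $L_g$ is a unit times a distinguished polynomial $P_g$ of degree $d$, and $G'=\varpi^{-d}P_g(\varpi X)$. We conclude by \eqref{EqWeier}, in which the exponent is arbitrary.
\end{proof}

\begin{proof}[Proof of corollary \ref{CorField}]
Let $K/\Q_p$ be finite and take $m=0$. Choose an integral generator $\beta$ of $K$, with minimal polynomial $H$. After adding an integer to $\beta$, we may assume that the monic odd polynomial $G=\pm XH(X)H(-X)$ is separable. For large $n$, by \eqref{EqWeier} and the lemmas of Hensel and Krasner, $G'$ has a root $\beta'$ generating $K$. Then $p\beta'$ is a zero of $L_g$.
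\end{proof}

\subsection{Proof of theorem \ref{TheoSha}}
Take $m=0$. For a rigid set $S$ with positive primes $Q$, put $g=g_S$ and $M_n=M_g/p^n$. Let $M_n^+$ be the kernel of the unramified quotient of rank one at $p$, or the submodule $\mu_{p^n}$ at $q\in Q$. Let $\Sel_Q(M_n)\subset H^1(G_S,M_n)$ be the group of classes which come locally from $M_n^+$ at $p$ and at each $q\in Q$. It depends only on $M_n$ and $Q$.

\begin{Lem}\label{LemBK}
The local conditions defining $\Sel_Q(M_n)$ are self-dual, and
\[
\Sel_Q(M_n)=\Sel_{\mathfrak p^\infty}(A_g/\Q)[p^n].
\]
\end{Lem}
\begin{proof}
Since $H^0(\Q,W_g)=0$, the right-hand side is the Selmer group of $M_n$ for the images of the Bloch--Kato groups $H^1_f(\Q_v,M_g)$, and these conditions are self-dual. We compare them with ours.

At $p$, we have $H^1_f(\Q_p,M_g)=H^1(\Q_p,M_g^+)$, and this group surjects onto $H^1(\Q_p,M_n^+)$, because $\bar\alpha\neq1$. At $q\in Q$, we have $t_q\neq0$. So $H^1(\Q_q,M_g)$ is finite and equal to $H^1_f(\Q_q,M_g)$. The connecting map $H^1(\Q_q,\Z_p)\to H^2(\Q_q,\Z_p(1))$ is injective, so this group is the image of $H^1(\Q_q,\Z_p(1))$, which surjects onto $H^1(\Q_q,\mu_{p^n})$. At the other bad primes there is no local cohomology.
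\end{proof}

\begin{proof}[Proof of theorem \ref{TheoSha}]
Let $Q_0$ be given by lemma \ref{LemPrimes} with $d=0$. Add an arbitrarily large negative prime to $Q_0$, and enlarge the result to a rigid set $S$ by lemma \ref{LemRigid}. Put $\rho=\rho_S$ and let $M_n$ be its reduction modulo $p^n$. Since $\mathsf A=1$, the group $\Sel_{Q_0}(\Mbar)$ vanishes. By lemma \ref{LemBK}, so does $\Sel_{Q_0}(M_n)$ for every $n$.

Write $B=\bigoplus_{i=1}^t\Z/p^{b_i}$ and fix $n$ larger than all the $b_i$. Let $\mathsf L$ be the alternating matrix of size $2t$ over $\Z/p^n$ with diagonal blocks
\[
\begin{pmatrix}0&p^{b_i}\\-p^{b_i}&0\end{pmatrix}.
\]
Its kernel is isomorphic to $B\oplus B$.

We choose positive primes $q_1,\dots,q_{2t}\notin S$ with $\rho(\sigma_{q_i})\equiv\diag([b],1)\bmod p^n$. At such a prime, $M_n=\mu_{p^n}\oplus\Z/p^n$. The coordinates $\varphi$ and $r$, and formula \eqref{EqPairing}, then make sense over $\Z/p^n$. By Poitou--Tate duality, there is a unique class $x_i$ which satisfies the conditions of $\Sel_{Q_0}(M_n)$ away from $q_i$ and has $r_{q_i}(x_i)=1$.

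The reductions of $x_1,\dots,x_{i-1}$ modulo $p$ are independent. By lemma \ref{LemIndep} and Nakayama's lemma, these classes define a surjection $G_{K_\rho}\to M_n^{i-1}$. We can thus choose $q_i$ so that $\varphi_{q_i}(x_j)=\mathsf L_{ij}$ for $j<i$. Reciprocity then gives $(\varphi_{q_i}(x_j))=\mathsf L$.

Put $Q=Q_0\cup\{q_1,\dots,q_{2t}\}$. By lemma \ref{LemRigid}, we can enlarge $S\cup Q$ to a rigid set $S'$ by negative primes in such a way that $\rho\bmod p^n$ is of type $S'$. Then $\rho_{S'}\equiv\rho\bmod p^n$. Put $g=g_{S'}$.

The group $\Sel_Q(M_n)$ consists of the combinations of the $x_j$ which are killed by every $\varphi_{q_i}$. So lemma \ref{LemBK} gives
\[
\Sel_{\mathfrak p^\infty}(A_g/\Q)[p^n]\simeq\ker\mathsf L\simeq B\oplus B .
\]
This group is killed by $p^{n-1}$, so it is the whole $\mathfrak p^\infty$-Selmer group. Hence $A_g(\Q)$ is finite and $\Sha(A_g/\Q)[\mathfrak p^\infty]\simeq B\oplus B$. The large prime added at the start divides $N_g$, so there are infinitely many such forms.
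\end{proof}

\end{document}
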